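\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tobs}{\tau_{\mathrm{obs}}}
\newcommand{\tacc}{\tau_{\mathrm{acc}}}

\title{Observability and Accessibility Indices of Discrete-Time Polynomial Control Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many time steps may be needed to distinguish two states of a discrete-time polynomial control system, or to reach an open set from a given state. The general estimates available so far are of Ackermann type. We prove that both numbers are bounded by a tower of exponentials whose height is linear in the state dimension, and that towers of linear height are attained by systems of degree at most four. It follows that deciding observability, and deciding accessibility, are \textsc{Tower}-complete problems. We also obtain a primitive recursive bound on the number of initial zeros of a nonzero polynomial recursive sequence.
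\end{abstract}

\section{Introduction}

We consider control systems of the form
\begin{equation}\label{sys}
x_{t+1}=f(x_t,u_t),\qquad y_t=h(x_t),\qquad t\ge 0,
\end{equation}
where $x_t\in\R^n$, $u_t\in\R^m$ with $m\ge0$, and $f,h$ are polynomial maps. Two initial states are \emph{distinguishable} if some input sequence makes their outputs differ at some time. The system is \emph{accessible} from $x$ if, for some $t$, the set $\mathcal R_t(x)$ of states reachable from $x$ at time $t$ has nonempty interior. The \emph{observability index} $\tobs$ is the least $L$ such that every distinguishable pair can be distinguished at some time $t<L$. The \emph{accessibility index} $\tacc$ is the least $L$ such that, whenever the system is accessible from $x$, some $\mathcal R_t(x)$ with $t\le L$ has nonempty interior. For linear systems both indices are at most $n$. Our aim is to find their worst-case growth for polynomial systems.

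The finiteness of $\tobs$ goes back to Sontag and Rouchaleau~\cite{SR} (see also~\cite{Sontag}), and finite tests for accessibility are given in~\cite{SPBK}. These results use the Hilbert basis theorem. They become effective through general bounds on ascending chains of ideals~\cite{Seidenberg,Moreno}, which grow like the Ackermann function of $n$. For systems without inputs, Novikov and Yakovenko~\cite{NY} obtain a doubly exponential bound on the number of consecutive points of an orbit lying on a hypersurface, assuming that $f$ preserves dimension. For arbitrary $f$ the estimate remains Ackermannian. The same question arises as the zeroness problem for polynomial recursive sequences. It is shown to be \textsc{PSpace}-hard in~\cite{CDMP}, where the improvement of the Ackermannian upper bound is raised as an open problem. When the input ranges over a finite set, no primitive recursive bound exists~\cite{BDSW}. To our knowledge, for systems of the form~\eqref{sys}, even without inputs, neither a primitive recursive upper bound nor a non-elementary lower bound was known.

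Two earlier ideas are used below. The first is a pigeonhole argument on irreducible components of sets of partial solutions, which appears in the effective difference Nullstellensatz of Ovchinnikov, Pogudin and Scanlon~\cite{OPS}. Their result concerns the existence of some infinite solution, whereas we must follow a prescribed initial state under all inputs. The second is Stockmeyer's method of measuring an exponentially long interval with a shorter one~\cite{Stockmeyer}. We implement it with a single deterministic polynomial map, using roots of unity.

Section~\ref{sec:upper} bounds both indices by towers of linear height. The bounds come from one result on the vanishing of the output of a polynomial system coupled with a linear one. Section~\ref{sec:lower} gives lower bounds of the same form, and Section~\ref{sec:complexity} determines the complexity of the two decision problems. Section~\ref{sec:switched} discusses finite input sets, and Section~\ref{sec:conclusion} lists what is left open.

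{\bf Notations:} We set $\exp_0(z)=z$ and $\exp_{k+1}(z)=2^{\exp_k(z)}$. A system has \emph{degree at most $d$} if its defining polynomials have degree at most $d$ in the state variables. The degree in the inputs and the numbers of inputs and outputs are never restricted, and we always take $d\ge2$. A system is \emph{observable} if any two distinct states are distinguishable. A \emph{variety} is a nonempty irreducible Zariski closed set, and $K(Y)$ is the function field of a variety $Y$ over $K$. We write $z^+$ for the value of a variable $z$ at the next time step.

\section{Upper bounds on the indices}\label{sec:upper}

\subsection{Vanishing of the output}

Let $K$ be an algebraically closed field and let $n,q\ge1$. We study systems of the form
\begin{equation}\label{skew}
x_{t+1}=f(x_t,u_t),\qquad \omega_{t+1}=A(x_t,u_t)\,\omega_t,\qquad y_t=C(x_t)\,\omega_t,
\end{equation}
where $x_t\in K^n$, $\omega_t\in K^q$, $u_t\in K^m$, and $f,A,C$ have polynomial entries. Let $Z_k$ be the set of initial states $(x_0,\omega_0)$ such that $y_t=0$ for all $t<k$ and all inputs. Put $Z_\infty=\bigcap_k Z_k$.

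\begin{theorem}\label{th:vanish}
Assume that the entries of $f$, $A$ and $C$ have degree at most $d$ in $x$. Then $Z_L=Z_\infty$ for some integer
\[
L\le \exp_{n+1}\big(8(n+q)\log_2 d\big).
\]
\end{theorem}

The height of the tower does not depend on $q$. This matters for accessibility, where we will take $q=2^n$.

The proof uses three lemmas and the following objects. For a variety $Y\subseteq K^n\times K^q$, let $\Phi(Y)$ be the Zariski closure of
\[
\{(f(x,u),A(x,u)\omega)\mid (x,\omega)\in Y,\ u\in K^m\},
\]
and let the \emph{base} $B(Y)$ be the closure of the projection of $Y$ to $K^n$. Since $Y\times K^m$ is irreducible, $\Phi(Y)$ and $B(Y)$ are varieties. Both operations preserve inclusions. By continuity, $\Phi^t(Y)$ is the closure of the set of states reachable from $Y$ at time $t$. Hence $Y\subseteq Z_k$ if and only if $C(x)\omega$ vanishes on $\Phi^t(Y)$ for every $t<k$.

We call a variety $Y$ \emph{$k$-silent} if $Y\subseteq Z_k$ and $Y\not\subseteq Z_\infty$. If $Y$ is $k$-silent and $s<k$, then $\Phi^s(Y)$ is $(k-s)$-silent, because the first nonzero output occurs at a time not smaller than $k$.

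\begin{lemma}\label{l:count}
For $k\ge1$, the set $Z_k$ is Zariski closed and has at most $d^{2(n+q)k}$ irreducible components.
\end{lemma}
\begin{proof}
As a polynomial in $(x_0,\omega_0)$, the output $y_t$ has degree at most $1+d+\dots+d^{t+1}\le d^{t+2}$. The set $Z_k$ is defined by the coefficients of $y_0,\dots,y_{k-1}$ with respect to the inputs, and these have degree at most $d^{k+1}\le d^{2k}$. By the B\'ezout inequality~\cite[Proposition~2.3]{HS}, a subset of $K^N$ defined by any number of polynomials of degree at most $D$ has at most $D^N$ irreducible components.
\end{proof}

\begin{lemma}\label{l:periodic}
Let $Y$ be a variety and let $P\ge1$. If $B(\Phi^P(Y))=B(Y)$ and $Y\subseteq Z_{qP}$, then $Y\subseteq Z_\infty$.
\end{lemma}
\begin{proof}
Put $B=B(Y)$ and write $y_t=H_t(x_0,u_0,\dots,u_{t-1})\,\omega_0$. Expand the rows of $H_t$ as polynomials in the inputs. We call the resulting coefficients, restricted to $B$, the \emph{rows of order $t$}. Let $\mathcal O_k\subseteq K(B)^q$ be the $K(B)$-span of the rows of order less than $k$, with $\mathcal O_0=\{0\}$. Since $K(B)\subseteq K(Y)$, we have $Y\subseteq Z_k$ if and only if $c(x)\omega=0$ in $K(Y)$ for every $c\in\mathcal O_k$. It therefore suffices to prove that $\mathcal O_k\subseteq\mathcal O_{qP}$ for all $k$.

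Let $u=(u_0,\dots,u_{P-1})$, and write $x_P=F(x_0,u)$ and $\omega_P=G(x_0,u)\omega_0$. By assumption, $F$ is a dominant map from $B\times K^{mP}$ to $B$. Composition with $F$ thus defines a field embedding $K(B)\to K(B)(u)$, and the map
\[
c\longmapsto c^*(x,u)=c(F(x,u))\,G(x,u)
\]
from $K(B)^q$ to $K(B)(u)^q$ is semilinear with respect to this embedding. The rows of order $t+P$ are exactly the coefficients, with respect to $u$, of the polynomials $c^*$, where $c$ ranges over the rows of order $t$.

Suppose that $\mathcal O_{k+P}=\mathcal O_k$, and let $c$ be a row of order less than $k+P$. Then $c\in\mathcal O_k$, so $c^*$ lies in the $K(B)(u)$-span of $\mathcal O_{k+P}$. The linear equations defining $\mathcal O_{k+P}$ do not involve $u$, so every coefficient of $c^*$ belongs to $\mathcal O_{k+P}$. This proves that $\mathcal O_{k+2P}=\mathcal O_{k+P}$. The chain $\mathcal O_0\subseteq\mathcal O_P\subseteq\mathcal O_{2P}\subseteq\cdots$ therefore increases strictly until it becomes constant, which happens after at most $q$ steps.
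\end{proof}

The dimension of $B(\Phi^t(Y))$ may go up as well as down with $t$, since each input adds parameters. The next lemma controls its minimum over a time interval. Define
\begin{equation}\label{rec}
L_0=1,\qquad L_{r+1}=(q+1)\,L_r\,\big(1+d^{2(n+q)L_r}\big).
\end{equation}

\begin{lemma}\label{l:descent}
Let $0\le r\le n+1$. If $Y$ is $L_r$-silent, then $\dim B(\Phi^t(Y))\le n-r$ for some $t<L_r$.
\end{lemma}
\begin{proof}
The case $r=0$ is trivial. Assume the statement for some $r\le n$. Put $k=L_r$ and $N=d^{2(n+q)k}$, so that $L_{r+1}=(q+1)k(N+1)$, and let $Y$ be $L_{r+1}$-silent.

The $N+1$ varieties $\Phi^{ik}(Y)$, $i=0,\dots,N$, are $k$-silent. By Lemma~\ref{l:count}, two of them, with indices $i<i'$, lie in the same irreducible component $W$ of $Z_k$. Then $W$ is $k$-silent as well. By the induction hypothesis there is $t<k$ such that the variety $B'=B(\Phi^t(W))$ has dimension at most $n-r$. Put $s=ik+t$ and $s'=i'k+t$. We have $s<s'<k(N+1)$, and both $B(\Phi^s(Y))$ and $B(\Phi^{s'}(Y))$ are contained in $B'$.

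If one of these two inclusions is strict, the corresponding base has dimension at most $n-r-1$, as required. Otherwise $Y'=\Phi^s(Y)$ satisfies $B(\Phi^P(Y'))=B(Y')$ with $P=s'-s$. Moreover $Y'$ is $(L_{r+1}-s)$-silent, and
\[
L_{r+1}-s\ge qk(N+1)\ge qP.
\]
This contradicts Lemma~\ref{l:periodic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vanish}]
Varieties have nonnegative dimension. By Lemma~\ref{l:descent} with $r=n+1$, no variety is $L_{n+1}$-silent. Applying this to single points gives $Z_{L_{n+1}}=Z_\infty$.

To estimate $L_{n+1}$, put $\gamma_r=8(n+q)L_r\log_2 d$. Then $\gamma_r\ge16$ and $q+1\le\gamma_r$. Since $\gamma^2\le2^{\gamma/2}$ and $1+2^{\gamma/4}\le 2^{\gamma/2}$ for $\gamma\ge16$, we obtain from~\eqref{rec}
\[
\gamma_{r+1}=(q+1)\,\gamma_r\,(1+2^{\gamma_r/4})\le 2^{\gamma_r}.
\]
Hence $L_{n+1}\le\gamma_{n+1}\le\exp_{n+1}(\gamma_0)$.
\end{proof}

Taking $m=0$, $q=1$, $A=1$ and $\omega_0=1$, and passing to an algebraic closure, we obtain the following bound for arbitrary polynomial maps.

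\begin{corollary}\label{cor}
Let $K$ be any field, let $f:K^n\to K^n$ and $g:K^n\to K^p$ be polynomial maps of degree at most $d$, and let $x\in K^n$. If $g(f^t(x))=0$ for all $t<\exp_{n+1}(8(n+1)\log_2d)$, then $g(f^t(x))=0$ for all $t$.
\end{corollary}

In particular, the zeroness of a polynomial recursive sequence over $\mathbb Q$ can be decided in primitive recursive time, by computing that many terms.

\subsection{Observability and accessibility}

We now return to~\eqref{sys}.

\begin{theorem}\label{th:upper}
Every system~\eqref{sys} of dimension $n$ and degree at most $d$ satisfies
\[
\tobs\le\exp_{2n+1}\big(8(2n+1)\log_2d\big),\qquad
\tacc\le\exp_{n+1}\big(2^{n+4}\log_2(nd)\big).
\]
\end{theorem}

\begin{proof}
A real polynomial vanishes for all real inputs if and only if it vanishes for all complex inputs. We may therefore apply Theorem~\ref{th:vanish} with $K=\C$.

For $\tobs$, consider two copies of~\eqref{sys} driven by the same input, with joint state $(x,x')$ of dimension $2n$. Take $q=1$, $A=1$ and $C=h(x)-h(x')$. The states $x$ and $x'$ cannot be distinguished before time $k$ if and only if $(x,x',1)\in Z_k$. The first bound follows.

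For $\tacc$, let $J_t$ be the Jacobian matrix of $x_t$ with respect to $(u_0,\dots,u_{t-1})$. By Sard's theorem and the implicit function theorem, $\mathcal R_t(x_0)$ has nonempty interior if and only if $J_t$ has rank $n$ for some input. Let $\omega$ range over the exterior algebra $\Lambda\C^n$, so that $q=2^n$. Introduce additional inputs $v^1,\dots,v^m$ and set
\[
\omega^+=\big(\Lambda(\partial_xf)\,\omega\big)\wedge(1+v^1\partial_{u^1}f)\wedge\dots\wedge(1+v^m\partial_{u^m}f).
\]
Here the derivatives are evaluated at $(x,u)$, and $\Lambda(M)$ is the algebra endomorphism of $\Lambda\C^n$ induced by a matrix $M$. Let the output be the component of $\omega$ of degree $n$. This system has the form~\eqref{skew}, with entries of degree at most $nd$ in $x$.

Start from $\omega_0=1$. By the chain rule, $\omega_t$ is the exterior product of the factors $1+v^j_s\,\partial x_t/\partial u^j_s$, for $s<t$ and $1\le j\le m$. The output at time $t$ is thus the sum of the $n\times n$ minors of $J_t$, multiplied by pairwise distinct monomials in the $v^j_s$. It vanishes for all inputs if and only if $\mathcal R_t(x_0)$ has empty interior. The second bound follows from Theorem~\ref{th:vanish}, since $8(n+2^n)\le2^{n+4}$.
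\end{proof}

\section{Lower bounds}\label{sec:lower}

The next result shows that the towers in Theorem~\ref{th:upper} cannot be avoided, and that their heights are optimal up to a constant factor.

\begin{theorem}\label{th:lower}
Let $n\ge13$ and $k=\lfloor (n-1)/12\rfloor$. There exist systems~\eqref{sys} of dimension $n$, with rational coefficients, of the following two kinds:
\begin{itemize}
\item[1.] an observable system without inputs, of degree at most $4$, with $\tobs\ge\exp_k(1)$;
\item[2.] a system of degree at most $3$, affine in the inputs and accessible from every state, with $\tacc\ge\exp_k(1)$.
\end{itemize}
\end{theorem}

Both examples come from one construction. A \emph{guarded map} is a pair of polynomial maps $F:\R^N\to\R^N$ and $G:\R^N\to\R^l$. The components of $G$ are its \emph{guards}. The \emph{exit time} of a point $z$ is
\[
\theta(z)=\inf\{t\ge0\mid G(F^t(z))\ne0\},
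\]
which may be infinite. We associate with $(F,G)$ the two systems
\begin{align}
z^+&=F(z),\qquad w^+=w,\qquad y=(z,\,wG(z)),\label{sysobs}\\
z^+&=F(z)+UG(z),\label{sysacc}
\end{align}
where $w\in\R$ is an additional state variable and $U\in\R^{N\times l}$ is the input.

\begin{lemma}\label{l:guard}
The following are equivalent: \eqref{sysobs} is observable; \eqref{sysacc} is accessible from every state; $\theta$ is finite everywhere. If $\theta(z)$ is finite, then the observability index of~\eqref{sysobs} and the accessibility index of~\eqref{sysacc} are at least $\theta(z)+1$.
\end{lemma}
\begin{proof}
In~\eqref{sysobs}, states with different $z$ are distinguished at time $0$. States $(z,w)$ and $(z,w')$ with $w\ne w'$ are first distinguished at time $\theta(z)$. In~\eqref{sysacc}, the set $\mathcal R_t(z)$ is a single point for $t\le\theta(z)$, and it equals $\R^N$ for $t=\theta(z)+1$.
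\end{proof}

We describe our guarded maps with complex variables. Separating real and imaginary parts doubles the dimension and does not increase the degree.

A \emph{$T$-clock} is a sequence equal to $1$ on one residue class modulo $T$ and to $0$ elsewhere. The times at which it equals $1$ are its \emph{ticks}. Given two polynomial functions $c$ and $\lambda$ of the state, a \emph{tester driven by $c$ with load $\lambda$} is a pair of variables $(a,p)$ with dynamics
\begin{equation}\label{tester}
a^+=(1-c)\,a^2+c\,\lambda,\qquad p^+=(1-c)\,e+c,\qquad\text{where } e=\tfrac12\,p\,(1+a).
\end{equation}
We call $e$ the \emph{value} of the tester.

\begin{lemma}\label{l:test}
Suppose that $c=1$ at time $s$ and that $c=0$ at the times $s+1,\dots,s+T-1$. Let $\lambda_0$ be the load at time $s$. Then $a=\lambda_0^{2^{T-1}}$ at time $s+T$. If moreover $\lambda_0^{2^T}=1$, then at time $s+T$ we have $e=1$ if $\lambda_0=1$, and $e=0$ otherwise.
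\end{lemma}
\begin{proof}
At time $s+1+r$, for $0\le r<T$, we have $a=\lambda_0^{2^r}$ and $p=\prod_{j<r}\frac12(1+\lambda_0^{2^j})$. At time $s+T$, therefore,
\[
e=2^{-T}\prod_{j<T}\big(1+\lambda_0^{2^j}\big)=2^{-T}\sum_{j<2^T}\lambda_0^{\,j},
\]
and the claim follows by summing the geometric progression.
\end{proof}

Thus $T$ time steps suffice to recognize one among $2^T$ roots of unity. We use this to turn a clock into an exponentially slower one.

Let $c_0$ be the constant $1$. For $i=1,\dots,k$, \emph{stage $i$} has the six variables $\zeta_i,\xi_i,b_i,c_i,a_i,p_i$. The pair $(a_i,p_i)$ is a tester driven by $c_{i-1}$ with load $\zeta_i\xi_i$ and value $e_i$. The other variables evolve by
\begin{equation}\label{stage}
\begin{aligned}
\zeta_i^+&=\zeta_i, & \xi_i^+&=(1-c_{i-1})\,\xi_i+c_{i-1}\,\zeta_i\xi_i,\\
b_i^+&=(1-c_{i-1})\,b_i^2+c_{i-1}\,\zeta_i,\qquad & c_i^+&=c_{i-1}\,e_i.
\end{aligned}
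\end{equation}
The guards of stage $i$ are
\begin{equation}\label{guards}
c_{i-1}(b_i+1)\qquad\text{and}\qquad c_{i-1}(a_i^2-1).
\end{equation}
All these polynomials have degree at most $3$. Define $T_0=1$ and $T_i=T_{i-1}2^{T_{i-1}}$, so that $T_i\ge\exp_i(1)$.

\begin{lemma}\label{l:clock}
The system formed by stages $1,\dots,k$ has the following properties.
\begin{itemize}
\item[1.] Consider any forward trajectory along which the guards~\eqref{guards} always vanish, and let $1\le i\le k$. Then $\zeta_i$ is a root of unity of order $2^{T_{i-1}}$, and $c_i$ is eventually a $T_i$-clock. Moreover, from some time on, $e_i$ equals $1$ at one tick of $c_{i-1}$ out of every $2^{T_{i-1}}$ consecutive ones, and equals $0$ at the other ticks.
\item[2.] There is a trajectory indexed by $\mathbb Z$ along which the guards~\eqref{guards} always vanish and the conclusions of Item 1 hold at all times.
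\end{itemize}
\end{lemma}
\begin{proof}
We argue by induction on $i$, noting that $c_0$ is a $T_0$-clock. Put $T=T_{i-1}$.

For Item 1, consider only times from which $c_{i-1}$ is a $T$-clock, and let $s$ be a tick. The variable $\xi_i$ is constant on $s+1,\dots,s+T$, and its value there is the load of the tester at time $s$. By~\eqref{stage} and Lemma~\ref{l:test}, at the tick $s+T$ we have
\begin{equation}\label{attick}
b_i=\zeta_i^{2^{T-1}},\qquad a_i=\xi_i^{2^{T-1}}.
\end{equation}
The guards then give $\zeta_i^{2^{T-1}}=-1$ and $\xi_i^{2^T}=1$. In particular $\zeta_i$ has order $2^T$. By Lemma~\ref{l:test}, at this tick $e_i$ equals $1$ if $\xi_i=1$, and $0$ otherwise. Since $\xi_i$ is multiplied by $\zeta_i$ at each tick, it runs cyclically through all the $2^T$-th roots of unity. This proves the assertion on $e_i$. Finally, $c_i^+=c_{i-1}e_i$ shows that $c_i$ is eventually a $T2^T$-clock.

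For Item 2, suppose that $c_{i-1}$ is a $T$-clock on $\mathbb Z$. Choose $\zeta_i$ of order $2^T$. Let $\xi_i$ equal $1$ at time $0$, and extend it to $\mathbb Z$ by~\eqref{stage}. At any time, the dynamics determine $a_i,p_i,b_i$ from the values of $\zeta_i$ and $\xi_i$ at the last earlier tick, and they then determine $c_i$. Equation~\eqref{attick} holds at every tick, so both guards vanish. The argument for Item 1 now applies at all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Consider the guarded map on $\R^{12k}$ formed by stages $1,\dots,k$, with the guards~\eqref{guards} and the additional guard $c_k$. Every exit time is finite. Indeed, if the guards~\eqref{guards} vanish forever, then $c_k$ has a tick by Item 1 of Lemma~\ref{l:clock}. On the trajectory of Item 2, the state that follows a tick of $c_k$ has exit time $T_k-1$.

Lemma~\ref{l:guard} gives systems with the required properties in dimensions $12k+1$ and $12k$, with indices at least $T_k\ge\exp_k(1)$. To reach dimension $n$, add to~\eqref{sysobs} constant variables that are part of the output, and add to~\eqref{sysacc} variables that are set directly by new inputs.
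\end{proof}

\begin{example}
The first periods are $T_1=2$, $T_2=8$, $T_3=2048$ and $T_4=2^{2059}$. There is thus an observable quartic system on $\R^{49}$ whose observability index is at least $2^{2059}$.
\end{example}

\begin{remark}
The trajectory of Item 2 of Lemma~\ref{l:clock} is an orbit of a cubic map of $\R^{12k}$ that stays on the hyperplane $\mathrm{Re}\,c_k=0$ for $T_k-1$ steps and then leaves it. Hence a tower of linear height is also necessary in Corollary~\ref{cor}, and the doubly exponential bound of~\cite{NY} does not extend to arbitrary maps.

Likewise, the dynamics of the $k$ stages and the vanishing of all the guards, including $c_k$, form a system of cubic difference equations in $6k$ complex unknowns. It has no infinite solution, but it can be satisfied for $T_k-1$ consecutive steps. The bound in the effective difference Nullstellensatz~\cite{OPS} therefore cannot be replaced by an elementary function of the degree and the number of unknowns.
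\end{remark}

\section{Complexity of the decision problems}\label{sec:complexity}

Following~\cite{Schmitz}, \textsc{Tower} is the class of problems decidable in time $\exp_{E(N)}(1)$ on instances of size $N$, for some elementary function $E$. Completeness is defined through elementary many-one reductions. A \textsc{Tower}-complete problem has no algorithm running in elementary time.

\begin{theorem}\label{th:complete}
For systems~\eqref{sys} with rational coefficients, deciding observability and deciding accessibility from every state are both \textsc{Tower}-complete. Hardness holds for systems of degree at most $8$ and, in the case of observability, without inputs.
\end{theorem}

The proof relies on a simulation of deterministic counter machines. Such a machine has finitely many counters, initially zero, and finitely many instructions, one of which is initial. An instruction is of one of three types:
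\begin{itemize}
\item an \emph{increment} adds one to a counter and moves to a given instruction;
\item a \emph{test} moves to one instruction if a counter is zero, and otherwise subtracts one from that counter and moves to another instruction;
\item a \emph{final} instruction, either \textsf{accept} or \textsf{reject}, leaves the configuration unchanged.
\end{itemize}

\begin{lemma}\label{l:machine}
Given a counter machine and $k\ge1$, one can construct, in time polynomial in $k$ and in the size of the machine, a guarded map with rational coefficients and degree at most $8$, whose guards have degree at most $3$, such that:
\begin{itemize}
\item[1.] if the machine accepts in fewer than $\exp_k(1)$ steps, then every exit time is finite;
\item[2.] if the machine never accepts, then some exit time is infinite.
\end{itemize}
\end{lemma}
\begin{proof}
Start with stages $1,\dots,k$ and their guards~\eqref{guards}. Write $c=c_{k-1}$, $T=T_{k-1}$ and $\zeta=\zeta_k$. Add a variable $\eta$ with $\eta^+=\eta$ and a variable $s_\alpha$ for each instruction $\alpha$. For each counter $j$, add a variable $\mu_j$ and a tester driven by $c$, with value $\varepsilon_j$ and with a load specified below.

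A configuration is \emph{encoded} by setting $s_\alpha=1$ for the current instruction, $s_\alpha=0$ for the others, and $\mu_j=\zeta^{\nu_j}$, where $\nu_j$ is the content of counter $j$.

For instructions $\alpha$ and $\beta$, define $\pi_{\alpha\beta}$ as follows. If $\alpha$ is an increment leading to $\beta$, or if $\alpha=\beta$ is final, put $\pi_{\alpha\beta}=1$. If $\alpha$ tests counter $j$ and leads to $\beta_0$ on zero and to $\beta_1$ otherwise, put $\pi_{\alpha\beta}=\varepsilon_j\delta_{\beta\beta_0}+(1-\varepsilon_j)\delta_{\beta\beta_1}$, where $\delta$ is the Kronecker symbol. In the remaining cases put $\pi_{\alpha\beta}=0$. Let $I_j$ be the sum of the $s_\alpha$ over the increments of counter $j$, and let $D_j$ be the corresponding sum over its tests. With $\alpha_0$ the initial instruction, set
\begin{align*}
S_\beta&=(1-e_k)\sum_\alpha s_\alpha\pi_{\alpha\beta}+e_k\,\delta_{\beta\alpha_0},\\
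M_j&=(1-e_k)\,\mu_j\big(1+(\zeta-1)I_j+(\eta-1)(1-\varepsilon_j)D_j\big)+e_k .
\end{align*}
The new variables evolve by
\[
s_\beta^+=(1-c)s_\beta+cS_\beta,\qquad \mu_j^+=(1-c)\mu_j+cM_j,
\]
and the tester of counter $j$ has load $M_j$. We add the guards $\eta\zeta-1$ and $s_{\mathsf{accept}}$. The degrees are as stated.

Consider a trajectory along which the guards~\eqref{guards} and $\eta\zeta-1$ vanish, at times from which Item 1 of Lemma~\ref{l:clock} applies. At a tick of $c$ with $e_k=1$, the variables are reset to the encoding of the initial configuration, whatever their previous values. The next $2^T-1$ ticks have $e_k=0$.

Suppose that, at one of these ticks, the variables encode a configuration whose counters are smaller than $2^T$. The tester of counter $j$ was loaded with the current value of $\mu_j$ at the preceding tick, and $\zeta$ has order $2^T$. By Lemma~\ref{l:test}, $\varepsilon_j$ equals $1$ if the counter is zero, and $0$ otherwise. Since $\eta=\zeta^{-1}$, the polynomials $S_\beta$ and $M_j$ encode the next configuration. Counters never exceed the number of steps performed. By induction, between two resets the variables encode exactly the configurations reached after $0,1,\dots,2^T-1$ steps.

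We have $2^T\ge\exp_k(1)$. If the machine accepts in fewer than $\exp_k(1)$ steps, then every such trajectory violates the guard $s_{\mathsf{accept}}$, which proves Item 1.

If the machine never accepts, take the trajectory of Item 2 of Lemma~\ref{l:clock}, starting just after a tick of $c$ with $e_k=1$. Set $\eta=\zeta^{-1}$, encode the initial configuration, and set both variables of each new tester to $1$. This is the state produced by a reset, so all guards vanish forever.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complete}]
For an instance of size $N$, Theorem~\ref{th:upper} bounds both indices by some $L\le\exp_{O(N)}(1)$. With one variable for each coordinate of the states and inputs up to time $L$, each of the two properties becomes a first-order sentence over the reals, of size elementary in $L$ and $N$. Such sentences can be decided in elementary time~\cite{Collins}. Both problems are therefore in \textsc{Tower}.

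Conversely, fix a problem in \textsc{Tower}. Counter machines simulate Turing machines with an elementary overhead~\cite{Minsky}. From an instance we can thus compute, in elementary time, an integer $k$ in unary and a counter machine that halts in fewer than $\exp_k(1)$ steps and accepts exactly when the instance is positive. Apply Lemma~\ref{l:machine} and then Lemma~\ref{l:guard}. The instance is positive if and only if~\eqref{sysobs} is observable, and if and only if~\eqref{sysacc} is accessible from every state.
\end{proof}

\section{The switched case}\label{sec:switched}

The proof of Theorem~\ref{th:vanish} uses the irreducibility of the input space, which makes $\Phi(Y)$ a single variety. For a switched system
\begin{equation}\label{switched}
x_{t+1}=f_{i_t}(x_t),\qquad y_t=h(x_t),
\end{equation}
with finitely many polynomial modes $f_i$, a variety has one successor for each mode, and the argument breaks down. The conclusion fails too. Deciding whether the output from a given rational state vanishes along all switching sequences is not primitive recursive~\cite{BDSW}, so no primitive recursive bound on the required horizon can exist. Interpolating the modes by a polynomial in $u$ does not contradict Theorem~\ref{th:vanish}, because the interpolated output need not vanish at the other values of $u$.

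The next result shows that this faster growth requires many switchings.

\begin{theorem}\label{th:switched}
Let~\eqref{switched} have dimension $n$ and degree at most $d$. Suppose that two states give different outputs after applying modes $i_1,\dots,i_\sigma$, in this order, for $t_1,\dots,t_\sigma\ge0$ steps. Then the same holds with durations satisfying
\[
t_j<\exp_{(2n+2)\sigma}\big(8(2n+1)\log_2d\big),\qquad j=1,\dots,\sigma.
\]
\end{theorem}
\begin{proof}
Let $F_j$ be the map $(x,x')\mapsto(f_{i_j}(x),f_{i_j}(x'))$, and put $g_\sigma(x,x')=h(x)-h(x')$ and $d_\sigma=d$. We define $g_j$ and $d_j$ by descending induction on $j$.

Suppose that $g_j$ has degree at most $d_j\ge d$, and put $\gamma_j=8(2n+1)\log_2d_j$. By Theorem~\ref{th:vanish}, there is an integer $\ell_j$ with $1\le \ell_j\le\exp_{2n+1}(\gamma_j)$ such that the map
\[
g_{j-1}=(g_j\circ F_j^t)_{t<\ell_j}
\]
vanishes at a point exactly when $g_j\circ F_j^t$ vanishes there for all $t$. Its degree is at most $d_{j-1}=d_j^{\ell_j}$. Hence
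\[
\gamma_{j-1}=\gamma_j\ell_j\le\exp_{2n+1}(\gamma_j)^2\le\exp_{2n+2}(\gamma_j).
\]
It follows that $\ell_j\le\exp_{(2n+2)\sigma}(\gamma_\sigma)$ for every $j$.

By construction, $g_0$ vanishes at a pair of states if and only if their outputs agree for all durations. The components of $g_0$ are the output differences for the durations $t_j<\ell_j$, which proves the theorem.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For every fixed degree $d\ge4$, the largest observability and accessibility indices of polynomial systems of dimension $n$ are both of the form $\exp_{\Theta(n)}(1)$, and the two associated decision problems are \textsc{Tower}-complete.

We have not determined the constant in the height of the tower. Asymptotically it lies between $1/12$ and $2$ for observability, and between $1/12$ and $1$ for accessibility. In addition, the slow trajectories of Section~\ref{sec:lower} start from algebraic points of very large degree. For a prescribed rational initial state, as in the zeroness problem of~\cite{CDMP}, Corollary~\ref{cor} lowers the known upper bound from Ackermann to \textsc{Tower}, but whether that problem is elementary remains open.

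\end{document}
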